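\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\FP}{\mathrm{FPdim}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Tr}{\mathrm{Tr}}
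\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Vect}{\mathrm{Vec}}
\newcommand{\sVec}{\mathrm{sVec}}
\newcommand{\be}{\mathbf{1}}
\numberwithin{equation}{section}

\begin{document}
\title{The non-semisimple part of the Witt group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Witt group of non-degenerate braided finite tensor categories over $\BC$ is the direct sum of the semisimple Witt group, a free abelian group of infinite rank, and an elementary abelian $2$-group. Infinitely many free generators come from tilting modules over quantum groups of type $D$.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{}
The subject of this paper is the Witt group $\W^{ns}$ of non-degenerate braided finite tensor categories over $\BC$. Its elements are such categories taken modulo Drinfeld centers, and its addition is the Deligne product, see \cite{LW, SY}. For semisimple categories the same construction gives the group $\W$ introduced in \cite{DMNO} and analyzed in \cite{DNO}.

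V.~Ostrik and A.~Utiralova proved that $\W$ is a proper subgroup of $\W^{ns}$ \cite[Theorem 5.20]{OU}. With the help of a computer they checked that a category with 17 simple objects, coming from the quantum group of type $G_2$ at a seventh root of unity, has no semisimple category in its Witt class. This leaves open even whether the index of $\W$ is finite, and we know of no later progress over $\BC$. (In odd characteristic, a class of order two without a semisimple representative was found by H.~Yadav, X.~Wang and Q.~Zhang \cite{YWZ}.) Our main result is the following.

\begin{theorem}\label{main}
(1) There is a decomposition
$$\W^{ns}=\W\oplus \W_\infty\oplus \W_2,$$
where $\W_\infty$ is a free abelian group of infinite rank and $\W_2$ is an elementary abelian $2$-group (possibly zero).

(2) The order of any torsion element of $\W^{ns}$ divides $32$.
\end{theorem}

\subsection{}
The rank is infinite because of an explicit family. Let $p=2n-1\ge 7$ be a prime and let $q$ be a primitive $p$-th root of unity. Consider the category $\C(\mathfrak{so}_{2n},e_{sr},p,q)$ attached in \cite{CEO, OU} to the subregular nilpotent element. Let $\C_q$ be its tensor subcategory corresponding to the root lattice.

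\begin{theorem}\label{main family}
(1) The category $\C_q$ has $n(n-1)$ trivial blocks and one block of type $\tilde D_n$, for a total of $n^2+1$ simple objects.

(2) We have $\FP(\C_q)=\left(\dfrac{p\cos(3\pi/2p)}{2\sin^2(\pi/2p)}\right)^2$.

(3) The category $\C_q$ is completely anisotropic and non-degenerate.

(4) The only tensor subcategories of $\C_q$ are $\Vect$ and $\C_q$.
\end{theorem}

\begin{theorem}\label{main basis}
Let $q$ run through the roots of unity of prime order $p\ge 7$ with positive imaginary part. The classes $[\C_q]$ are linearly independent modulo $\W$, and they form part of a basis for a suitable choice of $\W_\infty$.
\end{theorem}

\begin{remark}
For $p=7$ we get 17 simple objects and dimension $\approx 3054.07$, as in \cite[Theorem 1.4]{OU}. We expect that this is the $G_2$ example again, but we do not prove it.
\end{remark}

\subsection{}
Sections \ref{family} and \ref{algebras} prove Theorem \ref{main family}, with no machine computation. The strategy is borrowed from T.~Gannon's work on semisimple categories \cite{G}: Galois symmetry forces a small object into a local module, and then the twist bounds the algebra. In our case the small object is projective. The local module is supplied by Lemma \ref{local}, a version of the projector of A.~Kirillov and V.~Ostrik \cite{KO} which does not require separability.

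Section \ref{Witt} constructs a homomorphism on $\W^{ns}$ with kernel $\W$, by counting minimal non-semisimple subcategories. It is modeled on the work of A.~Davydov, D.~Nikshych and V.~Ostrik \cite{DNO} on the super Witt group, and it depends on the foundations laid in \cite{Sh, SY, CSZ, OU}. The splitting uses the theorem of T.~Johnson-Freyd and D.~Reutter \cite{JR}.

We do not determine the cardinalities of $\W_\infty$ and $\W_2$, see Section \ref{questions}.

\section{Categories $\C_q$}\label{family}
\subsection{Notations}
We follow the terminology of \cite{EGNO}. Tensor subcategories are full and closed under subquotients. We write $c^2_{X,Y}=c_{Y,X}c_{X,Y}$ for the double braiding.

In a ribbon category, $\Tr_U$ is the right partial trace over $U$, so that $\Tr_U(c_{U,U})=\theta_U$. For $t\in\BC^\times$ let $U_t\subset U$ be the generalized $t$-eigenspace of the twist $\theta_U$. For a simple object $X$ put
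$$h_X(U)=\Tr_U(c^2_{X,U})\in \BC .$$
This is a character of the Grothendieck ring; hence $|h_X(U)|\le \FP(U)$.

Let $\mu_p$ be the group of $p$-th roots of unity and let $\zeta=e^{2\pi i/p}$. Exponents of elements of $\mu_p$ are read in $\F_p$. Thus $z^{1/2}=z^n$ and $\zeta^{1/2}=-e^{\pi i/p}$.

The root lattice $Q$ of $\mathfrak{so}_{2n}$ consists of the vectors in $\Z^n$ with even sum, and $\rho=(n-1,\ldots,1,0)$. Let $W$ be the Weyl group and let $\iota$ be the diagram automorphism changing the sign of the last coordinate. We denote Weyl characters by $\chi_\lambda$ and indecomposable tilting modules by $T(\lambda)$. Unless stated otherwise, tilting modules have weights in $Q$.

\subsection{Blocks}\label{blocks}
Let $s_0,\ldots,s_n$ be the simple reflections of $W\ltimes pQ$, and let $C_w$ be the alcoves for its dot-action. The subregular canonical cell consists of the elements $w_i$, $0\le i\le n$, where $w_i$ is the product of the simple reflections along the shortest path from $0$ to $i$ in the affine Dynkin diagram. Let $F_i$ be the open wall between $C_{w_i}$ and $C_{w_is_i}$. Let $\mathsf P$ be the set of weights in $Q$ lying in some $F_i$ or in the interior of some $C_{w_i}$.

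The category $\C_q$ is a finite ribbon tensor category which receives a ribbon functor from tilting modules. We need the following facts. For (1)--(3) see \cite[Section 2.3, Propositions 3.3 and 3.13, Corollary 3.5, Lemma 3.10]{OU}. The formulas in (4) are standard, see e.g. \cite[Section 3.3]{BK}.

(1) The indecomposable projective objects of $\C_q$ are the $T(\lambda)$, $\lambda\in\mathsf P$. Every other $T(\lambda)\ne\be$ becomes zero in $\C_q$.

(2) If $\lambda\in F_i$, then $\ch\, T(\lambda)=\chi_\lambda$ and $T(\lambda)$ is simple in $\C_q$.

(3) The objects $T(w_i\cdot 0)$ are the indecomposable projectives of the principal block, which is of type $\tilde D_n$. The object $P_0=T(s_0\cdot 0)$ is the projective cover and the injective hull of $\be$. Its character is $\chi_{s_0\cdot 0}+1$, and it is uniserial with three composition factors $\be,X_1,\be$.

(4) The only eigenvalue of the twist on $T(\lambda)$ is $q^{|\lambda+\rho|^2-|\rho|^2}$. For a tilting module $T$ we have $\dim(T)=\ch(T)(q^{2\rho})$, and $h_X(T)=\ch(T)(q^{2(\lambda+\rho)})$ for $X=T(\lambda)$ as in (2).

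Since $p$ is odd, the map $\lambda\mapsto x=\lambda+\rho$ identifies the linkage classes in $Q$ with the $W$-orbits in $\F_p^n$. The set $\F_p/\pm1$ has exactly $n$ elements. If all of them occur among the coordinates of $x$, then $x$ is in the orbit of $\rho$. If exactly one element $\pm a$ is missing, then exactly one element $\pm b$ is repeated, and we say that $x$ is of \emph{type} $(a,b)$.

The vector $x$ lies on exactly one reflecting hyperplane if and only if it is of some type $(a,b)$ with $b\ne0$. Each such linkage class meets $\mathsf P$ once, because there is one wall $F_i$ for each $s_i$. So the simple objects outside of the principal block are projective and have types $(a,b)$ with $b\neq 0,\pm a$. There is one object of each type with $a\ne0$, and there are two objects, exchanged by $\iota$, of each type with $a=0$. This gives $n(n-1)$ objects and proves Theorem \ref{main family} (1).

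The twist of an object of type $(a,b)$ is $q^{b^2-a^2}$. As $p$ is prime, this is different from $1$. Therefore
\begin{equation}\label{twist one}
U=U_1\quad\mbox{if and only if $U$ lies in the principal block.}
\end{equation}
Finally, the affine root of the wall $F_i$ is the sum of the simple roots along a path, so it contains the affine simple root once. Hence for $\lambda\in F_i$ the two repeated coordinates of $x$ satisfy
\begin{equation}\label{level one}
\pm x_j\pm x_k=p.
\end{equation}

\subsection{A Fourier transform}
We will read off tensor products from functions on $\mu_p\times\mu_p$. Put
$$\kappa_a(v)=v^a+v^{-a},\qquad \phi_{a,b}(y,z)=\kappa_a(y)(z^b-z^{-b}),\qquad D=\kappa_1(z)-\kappa_1(y).$$
Let $\epsilon_a=1/2$ if $a=0$ in $\F_p$, and $\epsilon_a=1$ otherwise. The functions $\phi_{a,b}$ with $a\in\F_p/\pm1$, $b\in\F_p^\times/\pm1$ are pairwise orthogonal. Call a point $(y,z)\in\mu_p\times \mu_p$ \emph{admissible} if $z\ne 1,y^{\pm1}$.

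The coordinates of the torus element $q^{2\rho}$ represent $\mu_p$ modulo inversion. For $y\in\mu_p$ and $z\in\BC^\times$, let $t(y,z)$ be obtained from $q^{2\rho}$ by replacing the coordinate $y^{\pm1}$ with $z$. For $f\in\Z[Q]^W$ set
$$f(y,z)=\tfrac12(f+\iota f)(t(y,z)).$$
If $y\ne1$, then $t(y,z)$ has a coordinate equal to $1$, so $f(y,z)=f(t(y,z))$. We write $T(y,z)$ when $f=\ch(T)$. By \ref{blocks} (4), we have $T(y,y^{\pm1})=\dim(T)$ and
\begin{equation}\label{hopf}
h_X(T)=T(q^{2a},q^{2b})\quad\mbox{for $X$ of type $(a,b)$.}
\end{equation}
For $a=0$ the left hand side must be averaged over the two objects of this type. The points occurring in \eqref{hopf} are precisely the admissible ones.

Consider the Laurent polynomial in $z$
\begin{equation}\label{kernel}
K(y,z)=\sum_{|a|<n}\kappa_a(y)z^a=\frac{z^{-n}(z^p-1)(z-1)\kappa_n(y)}{D},
\end{equation}
where the second equality follows by summing two geometric series. Define a function on $\mu_p\times\mu_p$ by
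$$\widehat f=\frac zp\,\frac{\partial}{\partial z}\bigl(K(y,z)f(y,z)\bigr).$$

\begin{lemma}\label{fourier}
(1) If $X$ is simple of type $(a,b)$, then $\widehat X=\pm\epsilon_a\phi_{a,b}$, with a sign independent of the choice of $X$. The transform of a projective object of the principal block is a linear combination of the $\phi_{c,c}$, and
$$\widehat{P_0}=-\phi_{1/2,1/2}-\phi_{3/2,3/2}.$$

(2) At admissible points $\widehat f=f\,\phi_{1/2,1/2}/D$.

(3) If a tilting module $T$ is zero in $\C_q$, then $\widehat T=0$.

(4) If $P\in\C_q$ is projective and $T$ is a tilting module with $\iota$-invariant character, then $\widehat{P\otimes T}=T(y,z)\widehat P$.
\end{lemma}

\begin{proof}
(1) Let $x=\lambda+\rho$. Weyl's formula gives
$$\tfrac12(\chi_\lambda+\iota\chi_\lambda)(v)=\det(\kappa_{x_i}(v_j))/\det(\kappa_{\rho_i}(v_j)).$$
At $v=q^{2\rho}$ the matrix in the denominator is the discrete cosine matrix $(\kappa_a(y))$. By the orthogonality relations, the cofactor of its entry $\kappa_a(y)$ is $\gamma_y\epsilon_a\kappa_a(y)$, where $\gamma_y\ne0$ does not depend on $a$.

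Now take $v=t(y,z)$ and expand both determinants along the column containing $z$. The denominator is $\gamma_yK(y,z)$, and we find that $K(y,z)\chi_\lambda(y,z)$ equals
$$\begin{cases}
\pm\sum_i\epsilon_{x_i}\kappa_{x_i}(y)\kappa_{x_i}(z)&\mbox{if $\lambda$ is linked to $0$},\\
\pm\epsilon_a\kappa_a(y)(\kappa_{x_j}(z)-\kappa_{x_k}(z))&\mbox{if $x$ is of type $(a,b)$, with $x_j,x_k\equiv\pm b$},\\
0&\mbox{otherwise.}
\end{cases}$$
In the first line the sign is that of the permutation relating $x$ to $\rho$ in $(\F_p/\pm1)^n$. Accordingly, $\widehat{\chi_\lambda}$ is a combination of the $\phi_{c,c}$, a multiple of $\phi_{a,b}$, or zero.

For $z\in\mu_p$ we have $\frac zp\frac{\partial}{\partial z}(\kappa_k(z)-\kappa_{p-k}(z))=z^k-z^{-k}$. Together with \eqref{level one} this gives $\widehat X$. Objects exchanged by $\iota$ have the same transform. Finally, $s_0\cdot0+\rho=(n+1,n,n-3,\ldots,0)$, so
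$$K\cdot P_0(y,z)=\kappa_{n}(y)(\kappa_{n-1}(z)-\kappa_n(z))+\kappa_{n+1}(y)(\kappa_{n-2}(z)-\kappa_{n+1}(z)).$$
Since $n=1/2$ in $\F_p$, we get the formula for $\widehat{P_0}$.

(2) By \eqref{kernel}, at admissible points $K=0$ and $\frac zp\frac{\partial K}{\partial z}=\phi_{1/2,1/2}/D$.

(3) We may assume that $T$ is indecomposable. By \eqref{hopf} and (2), $\widehat T(1,z)=0$ for all $z\in\mu_p$. By the linkage principle and the computation in (1), $\widehat T$ is a multiple of a single $\phi_{a,b}$ or a combination of the $\phi_{c,c}$. In either case these functions remain linearly independent at $y=1$.

(4) By (3), the left hand side can be computed in the category of tilting modules. The function $K\cdot P(y,z)$ vanishes on $\mu_p\times\mu_p$: the first factor vanishes for $z\ne y^{\pm1}$, and the second one equals $\dim(P)=0$ for $z=y^{\pm1}$. Now apply the Leibniz rule.
\end{proof}

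In particular, the coefficient of $\phi_{a,b}$ in $\widehat P$, for $b\neq0,\pm a$, is $\pm\epsilon_a$ times the number of summands of $P$ of type $(a,b)$.

\subsection{Frobenius-Perron dimensions}
Put $o=(\zeta^{1/2},\zeta)$. This point is admissible.

\begin{proposition}\label{FP}
(1) For every tilting module $T$ we have $\FP(T)=T(o)$.

(2) Let $q=\zeta^k$. There is a unique simple projective object $X$ with $h_X=\FP$, and its twist is $\zeta^{3/(16k)}$.
\end{proposition}

\begin{proof}
(1) Let $R=\sum_X\FP(X)P(X)$, where $X$ runs through the simple objects and $P(X)$ is the projective cover. It satisfies $R\otimes U=\FP(U)R$, see \cite[Section 6.1]{EGNO}. By Lemma \ref{fourier} (1), $\widehat R\ne0$. Let $(y,z)$ be any point where $\widehat R$ does not vanish. Then $z\ne1$, and Lemma \ref{fourier} (4) gives $\FP(T)=T(y,z)$ for all $T$ with $\iota$-invariant character.

Take for $T$ the tensor square of the vector representation; then $T(y,z)=(1+D)^2$. On $\mu_p\times(\mu_p\setminus\{1\})$ we have $1+D>-3$. The maximum of $1+D$ is $1+2\cos(2\pi/p)+2\cos(\pi/p)>3$, and it is attained only at the four points $(\zeta^{\pm1/2},\zeta^{\pm1})$. On the other hand, $T(o)\le\FP(T)$ by \eqref{hopf}. So $\widehat R$ is supported on these four points, and the claim holds for $\iota$-invariant characters.

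For arbitrary $T$, apply this to $T\oplus\iota T$ and $T\otimes\iota T$. We see that $\FP(T)$ is a root of the polynomial $(s-T(o))^2$.

(2) A character which is non-zero on a projective object $P$ is determined by its values on projective objects, since $h(U)=h(U\otimes P)/h(P)$. By \eqref{hopf} and the uniqueness of the maximum above, $h_X=\FP$ exactly for the type $(a,b)=(1/(4k),1/(2k))$. The twist is $\zeta^{k(b^2-a^2)}$.
\end{proof}

By Lemma \ref{fourier} (2), a projective object $P$ satisfies
\begin{equation}\label{FPhat}
\FP(P)=\widehat P(o)D(o)/\phi_{1/2,1/2}(o).
\end{equation}
In particular, $\widehat P=0$ implies $P=0$.

Let $L$ be the simple object of type $(1/2,1)$. It is self-dual, its character is $\iota$-invariant, and $\theta_L=q^{3/4}\neq1$. Since $\widehat L=\pm\phi_{1/2,1}$, we have
\begin{equation}\label{Lchar}
L(y,z)=\pm D\,\kappa_{1/2}(z)\quad\mbox{for }y,z\in\mu_p,\ z\ne1.
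\end{equation}
Indeed, this follows from Lemma \ref{fourier} (2) at admissible points, and both sides vanish for $z=y^{\pm1}$.

\begin{proof}[Proof of Theorem \ref{main family} (2)]
The squared norm of $\phi_{1/2,1}$ is $4p^2$, and its coefficient in $\widehat R$ is $\pm\FP(L)$. Since $\widehat R$ is supported on four points, we get $\FP(L)=|\widehat R(o)\phi_{1/2,1}(o)|/p^2$. Applying \eqref{FPhat} to $L$ and to $R$ gives
$$\FP(\C_q)=\FP(R)=p^2D(o)^2/|\phi_{1/2,1/2}(o)|^2.$$
It remains to substitute $D(o)=4\cos\frac{3\pi}{2p}\cos\frac\pi{2p}$ and $|\phi_{1/2,1/2}(o)|=4\sin\frac\pi{2p}\sin\frac\pi p$.
\end{proof}

\subsection{Tensor products with $L$}
The next result contains everything we need to know about fusion in $\C_q$.

\begin{proposition}\label{L}
(1) For $U$ in the principal block, $(L\otimes U)_{\theta_L}\simeq L^{\oplus[U:\be]}$.

(2) We have $\FP(P_0)>2\,\FP(L)$.

(3) We have $h_L(U)\ne0$ for every non-zero object $U$.
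\end{proposition}

\begin{proof}
(1) The function \eqref{Lchar} is a combination of monomials $y^\varepsilon z^\delta$ such that $\delta-\varepsilon\in\{\pm1/2,\pm3/2\}$. Let $P$ be a projective object of the principal block. By Lemma \ref{fourier} (1) and (4), any summand of $L\otimes P$ outside of the principal block has a type $(a,b)$ with $b-a\in\{\pm1/2,\pm3/2\}$, for a suitable choice of signs of $a$ and $b$. If its twist is $\theta_L$, then $(b-a)(b+a)=3/4$. Thus $(b-a,b+a)$ is $\pm(1/2,3/2)$ or $\pm(3/2,1/2)$, and the type is $(1/2,1)$ in all cases.

Since $U$ is a quotient of such a $P$, the object $(L\otimes U)_{\theta_L}$ is a multiple of $L$. The multiplicity is $\dim\Hom(L,L\otimes U)=\dim\Hom(L\otimes L,U)$. We compute
$$\widehat{L\otimes L}=D\,\kappa_{1/2}(z)\,\phi_{1/2,1}=\phi_{1/2,5/2}-\phi_{3/2,1/2}-\phi_{1/2,1/2}-\phi_{3/2,3/2}.$$
The first two terms are not of the form $\pm\phi_{c,c}$. So the component of $L\otimes L$ in the principal block has transform $\widehat{P_0}$. It contains $P_0$ as a summand, since $L\otimes L$ is projective and maps onto $\be$. The complement has zero transform and is therefore zero. Hence the multiplicity is $\dim\Hom(P_0,U)=[U:\be]$.

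(2) Let $s=2\cos(\pi/p)>1.8$. At the point $o$ we have $\kappa_1(y)=-s$ and $\kappa_1(z)=s^2-2$. Also $\phi_{3/2,3/2}=(\kappa_1(y)-1)(\kappa_1(z)+1)\phi_{1/2,1/2}$. So \eqref{FPhat} and \eqref{Lchar} give
$$\FP(P_0)=D(o)\bigl((s+1)(s^2-1)-1\bigr),\qquad \FP(L)=D(o)s.$$
The ratio is $s^2+s-1-2/s>2$.

(3) The object $U\otimes L$ is projective, so it comes from a tilting module. By \eqref{hopf}, $h_L(U)h_L(L)=(U\otimes L)(q,q^2)$. By Proposition \ref{FP} (1), this is the image of $\FP(U\otimes L)\neq0$ under the Galois automorphism $\zeta\mapsto q^2$.
\end{proof}

\section{Commutative exact algebras}\label{algebras}
\subsection{Known results}\label{known}
Let $\C$ be a braided finite tensor category. A commutative algebra in $\C$ is exact and indecomposable if and only if it is simple \cite[Theorem 7.1]{CSZ}. The category $\C$ is \emph{completely anisotropic} if $\be$ is its only simple commutative algebra; this property passes to tensor subcategories. We denote by $\K'$ the centralizer of a tensor subcategory $\K$, and by $\K_1\vee\K_2$ the tensor subcategory generated by $\K_1$ and $\K_2$. We will use the following facts.

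(a) Let $A$ be a simple commutative algebra. Then $\Hom(\be,A)=\BC$, and the category $\C_A$ of right modules is a finite tensor category. The free module functor is central and surjective. The dimension of $M$ in $\C_A$ is $\FP(M)/\FP(A)$, so $\FP(M)\ge\FP(A)$ for $M\ne0$. If $\C$ is non-degenerate, then the tensor subcategory $\C_A^{loc}$ of local modules is non-degenerate, is Witt equivalent to $\C$, and has dimension $\FP(\C)/\FP(A)^2$. See \cite[Sections 5 and 7]{SY} and \cite[Lemma 6.2.4]{EGNO}.

(b) Let $F:\C\to\A$ be a central (for example, braided) tensor functor to a finite tensor category, with right adjoint $I$. Then $I(\be)$ is a simple commutative algebra, the image of $F$ is equivalent to $\C_{I(\be)}$, and $\FP(I(\be))=\FP(\C)/\FP(\mathrm{Im}\,F)$. See \cite[Proposition 6.6]{SY}.

(c) We have $\FP(\K_1\vee\K_2)\FP(\K_1\cap\K_2)=\FP(\K_1)\FP(\K_2)$. If $\C$ is non-degenerate, then $\FP(\K)\FP(\K')=\FP(\C)$ and $\K''=\K$. See \cite[Section 4]{Sh}.

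(d) We have $\Ext^1(\be,\be)=0$ \cite[Theorem 4.4.1]{EGNO}. Hence a category of dimension $\le2$ is semisimple, with at most two simple objects, all invertible. The image of a semisimple category under a tensor functor is semisimple \cite[Theorem 6.1.16]{EGNO}. In a non-semisimple category $\be$ is not injective, so there is a non-split extension
\begin{equation}\label{ext}
0\to\be\to E\to X\to0\quad\mbox{with $X$ simple.}
\end{equation}

\begin{lemma}\label{embed}
Let $\C$ be completely anisotropic. Then any central functor from $\C$ to a finite tensor category is an equivalence onto a tensor subcategory. Any symmetric tensor subcategory of $\C$ is $\Vect$ or $\sVec$.
\end{lemma}

\begin{proof}
The first claim is immediate from (b). For the second, apply it to the super fiber functor, which exists by Deligne's theorem \cite[Section 9.11]{EGNO}.
\end{proof}

\subsection{Local modules in ribbon categories}
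In this subsection $\C$ is ribbon and $A$ is a commutative algebra with multiplication $m$.

\begin{lemma}\label{unipotent}
If $A$ is simple and $A=A_1$, then $\theta_A=\Id$.
\end{lemma}

\begin{proof}
By commutativity $\theta_A$ is an algebra automorphism, so $\partial=\log\theta_A$ is a nilpotent derivation. Suppose that $\partial^k\ne0$ and $\partial^{k+1}=0$ with $k\ge1$. Then $0=\partial^{2k}m=\binom{2k}{k}m(\partial^k\otimes\partial^k)$. So the image of $\partial^k$ generates a non-zero ideal with zero square, which is impossible.
\end{proof}

\begin{lemma}\label{local}
Assume that $\theta_A=\Id$, and let $X$ be a simple object with $h_X(A)\ne0$. Then the free module $X\otimes A$ has a non-zero local quotient $M$, and $\theta_M$ is the scalar $\theta_X$.
\end{lemma}

\begin{proof}
Let $N=X\otimes A$, with action $r=X\otimes m$. Put $r'=r\circ c^2_{N,A}$ and $c=c_{A,A}$. Since $\theta_A=\Id$, we have $r'=\theta_N\,r\,(\theta_N^{-1}\otimes A)$. So $r'$ is also an action:
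\begin{equation}\label{act1}
r'(r'\otimes A)=r'(N\otimes m).
\end{equation}
The identities $c^2_{N\otimes A,A}=(N\otimes c)(c^2_{N,A}\otimes A)(N\otimes c)$ and $mc=m$ give
\begin{equation}\label{act2}
r'(r\otimes A)=r(r'\otimes A)(N\otimes c).
\end{equation}
Hence $r((r-r')\otimes A)(N\otimes c)=(r-r')(r\otimes A)$. So the image $J$ of $r-r'$ is a submodule, and $M=N/J$ is local.

To see that $M\ne0$, consider the partial trace $\tau=\Tr_A(r'):N\to X$ of the morphism $r':N\otimes A\to X\otimes A$. Its restriction to $X\subset N$ is $h_X(A)\ne0$, so it suffices to show that $\tau r=\tau r'$. By \eqref{act2} and the cyclicity of the trace,
$$\tau r=\Tr_A\bigl((X\otimes m)(r'\otimes A)(N\otimes c)\bigr)=\Tr_{A\otimes A}\bigl((r'\otimes A)(N\otimes c(A\otimes m))\bigr).$$
We take the trace over the last factor first. Since $c(A\otimes m)=(m\otimes A)(A\otimes c)(c\otimes A)$, we have $\Tr_A(c(A\otimes m))=m(A\otimes\theta_A)c=m$. Therefore $\tau r=\Tr_A(r'(N\otimes m))$, which equals $\tau r'$ by \eqref{act1}.

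Finally, $\theta_M$ is $A$-linear because $M$ is local and $\theta_A=\Id$. As $M$ is generated by the image of $X$, we get $\theta_M=\theta_X$.
\end{proof}

\subsection{Proof of Theorem \ref{main family} (3) and (4)}
Let $A\in\C_q$ be a simple commutative algebra. We show that $A=\be$.

Assume first that $A=A_1$. By \eqref{twist one}, $A$ lies in the principal block. Lemmas \ref{unipotent} and \ref{local} and Proposition \ref{L} (3) give a non-zero $A$-module $M$ which, as an object, is a quotient of $(L\otimes A)_{\theta_L}$. By Proposition \ref{L} (1), $M$ is a sum of at most $[A:\be]$ copies of $L$. So by \ref{known} (a),
\begin{equation}\label{bound}
\FP(A)\le[A:\be]\,\FP(L).
\end{equation}
Any simple subobject $X\subset A$ generates $A$ as an ideal, so the action $M\otimes X\to M$ is non-zero. Thus $\Hom(L\otimes X,L)\ne0$, and $X\simeq\be$ by Proposition \ref{L} (1). Hence the socle of $A$ is $\be$, and $A$ embeds in $P_0$.

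If $A\ne\be$, then either $A\simeq P_0$ or $A$ has composition factors $\be,X_1$. In the first case \eqref{bound} reads $\FP(P_0)\le2\,\FP(L)$. In the second case it reads $\FP(P_0)-1\le\FP(L)$. Both contradict Proposition \ref{L} (2).

Now let $A$ be arbitrary. By \cite[Proposition 5.8 and Lemma 5.10]{OU}, the decomposition $A=\bigoplus_tA_t$ is a strong grading and $A_1$ is a simple commutative algebra. So $A_1=\be$, and each non-zero $A_t$ is invertible \cite[Corollary 5.5]{OU}. For $t\ne1$ the object $A_t$ is projective, and a non-semisimple category has no projective invertible objects. Thus $A=\be$, and $\C_q$ is completely anisotropic.

Next, let $g$ be an invertible object with $g\otimes g\simeq\be$. It is not projective, so it lies in the principal block and $\theta_g=1$. The scalar $c^2_{L,g}=\theta_{L\otimes g}/\theta_L$ is both a sign and a $p$-th root of unity, so it is $1$. Proposition \ref{L} (1) then gives $g\simeq\be$. By Lemma \ref{embed}, the only symmetric tensor subcategory of $\C_q$ is $\Vect$. In particular, $\C_q$ is non-degenerate. This proves (3).

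A semisimple tensor subcategory contains no non-zero projective object $P$ of $\C_q$, because $P_0$ is a summand of $P\otimes P^*$. So it lies in the principal block and has trivial twist. It is therefore symmetric and equal to $\Vect$. A non-semisimple tensor subcategory contains an extension \eqref{ext}, hence it contains the length two subobject of $P_0$. Since $\K\cap\K'$ is symmetric, one of $\K,\K'$ must be semisimple. Thus $\K=\Vect$ or $\K=\K''=\C_q$. This proves (4). \qed

\begin{proposition}\label{distinct}
Let $q,q'$ be roots of unity of prime orders $\ge7$. If $\C_q\simeq\C_{q'}$ as braided categories, then $q'=q$. If $\C_q^{rev}\simeq\C_{q'}$, then $q'=q^{-1}$.
\end{proposition}

\begin{proof}
Two ribbon structures differ by a $\Z/2$-grading. The trivial component of such a grading contains $P_0$, so it is all of $\C_q$ by Theorem \ref{main family} (4). Hence the ribbon structure is unique, and the twist in Proposition \ref{FP} (2) is an invariant of the braided category. It determines $p$ and $k$. Reversing the braiding replaces $h_X(U)$ by $h_X(U^*)$ and $\theta$ by $\theta^{-1}$, so it inverts this invariant.
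\end{proof}

\section{Witt group}\label{Witt}
By \cite[Proposition 5.18]{OU}, every class $[\C]\in\W^{ns}$ has a unique completely anisotropic representative, namely $\C_A^{loc}$ for a maximal simple commutative algebra $A$. It follows that a class lies in $\W$ if and only if this representative is semisimple.

\subsection{Components}
\begin{definition}
A \emph{component} of a braided finite tensor category is a tensor subcategory which is minimal among the non-semisimple ones.
\end{definition}

A category is semisimple if and only if it has no components. A component is generated by any extension \eqref{ext} that it contains.

\begin{lemma}\label{index}
Let $\C$ be non-degenerate and let $\M\subset\C$ be a tensor subcategory with $\FP(\C)\le2\,\FP(\M)$. Then $\M$ contains every component of $\C$.
\end{lemma}

\begin{proof}
By \ref{known} (c) and (d), $\M$ is the centralizer of an invertible object $g$ with $g\otimes g\simeq\be$. The double braiding with $g$ defines a natural automorphism of the identity functor whose square is the identity. It acts by a sign on the indecomposable object $E$ in \eqref{ext}. This sign is $+1$ since $\be\subset E$.
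\end{proof}

\begin{proposition}\label{comp}
Let $\C$ be non-degenerate and completely anisotropic, and let $\B$ be a component of $\C$.

(1) Every proper tensor subcategory of $\B$ lies in $\B\cap\B'$.

(2) If \eqref{ext} is an extension in $\B$, then $X$ generates $\B$. In particular, $\C$ has finitely many components.

(3) Let $\K_1,\K_2\subset\C$ centralize each other, and assume that $\B\subset\K_1\vee\K_2$. Then $\B$ lies in exactly one of $\K_1,\K_2$. In particular, for any tensor subcategory $\K$, it lies in exactly one of $\K,\K'$.

(4) No component other than $\B$ is equivalent to $\B^{rev}$.
\end{proposition}

\begin{proof}
For any $\K$ we have $\FP(\K\cap\K')\le2$ by Lemma \ref{embed}. So \ref{known} (c) and Lemma \ref{index} show that $\B\subset\K\vee\K'$.

(1) Let $\cS\subsetneq\B$; it is semisimple. We have $\B\vee\cS'=\cS\vee\cS'$, so by \ref{known} (c)
$$\FP(\B\cap\cS')\,\FP(\cS)=\FP(\B)\,\FP(\cS\cap\cS').$$
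Applying \ref{known} (c) again, we get $\B=\cS\vee(\B\cap\cS')$. Thus $\B$ is the image of $\cS\boxtimes(\B\cap\cS')$, and $\B\cap\cS'$ cannot be semisimple. By minimality, $\B\subset\cS'$.

(2) Suppose that $X$ does not generate $\B$. Then $X\in\B\cap\B'$ by (1). As $X\not\simeq\be$, it is the odd line in $\sVec$. Both $\be$ and $X$ centralize $E$. By naturality, $\eta=c^2_{E,E}-\Id$ factors as
$$E\otimes E\to X\otimes X\to\be\otimes\be\to E\otimes E.$$
Since $c_{\be,\be}=1$ and $c_{X,X}=-1$, we get $c_{E,E}\,\eta=\eta$ and $\eta\,c_{E,E}=-\eta$. But $\eta$ commutes with $c_{E,E}$, so $\eta=0$. Then $E$ generates a non-semisimple symmetric subcategory, contrary to Lemma \ref{embed}.

(3) The intersection $\K_1\cap\K_2$ is symmetric, so it is $\Vect$ or $\sVec$ and does not contain $\B$. Consider the surjective braided functor $G:\K_1\boxtimes\K_2\to\K_1\vee\K_2$ and its algebra $R=I(\be)$ from \ref{known} (b). We have $\FP(R)=\FP(\K_1\cap\K_2)$. So either $R=\be$, or $R=\be\oplus g$, where $g$ is the external square of the odd line and $G(g)\simeq\be$. In both cases the simple algebra $R$ is separable, and $G$ sends simple objects to semisimple ones.

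Let $X$ be as in (2). It is a summand of $G(Y)$ for some simple $Y$. Therefore
$$\Ext^1(Y,R)=\Ext^1(G(Y),\be)\ne0.$$
Replacing $Y$ by $Y\otimes g$ if necessary, we may assume that $\Ext^1(Y,\be)\ne0$. By the K\"unneth formula, $Y$ is of the form $Y_1\boxtimes\be$ or $\be\boxtimes Y_2$. Hence $X$ lies in $\K_1$ or in $\K_2$, and so does $\B$ by (2).

(4) Let $\B_1\ne\B$ be a component with $\B_1\simeq\B^{rev}$. By (3) it centralizes $\B$. Let $G:\B\boxtimes\B_1\to\B\vee\B_1$ and $R$ be as above, so $\FP(R)\le2$. The tensor product functor $\B\boxtimes\B^{rev}\to\B$ is central. It gives a simple commutative algebra $S\in\B\boxtimes\B_1$ with $\FP(S)=\FP(\B)>2$.

The quotient of $G(S)$ by a maximal ideal is a simple commutative algebra in $\C$, so it is $\be$. By adjunction we get an algebra homomorphism $S\to R$. It is injective because $S$ is simple, and this contradicts $\FP(S)>\FP(R)$.
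\end{proof}

\subsection{Algebras in Deligne products}
The following result extends a special case of \cite[Theorem 3.6]{DNO} to non-semisimple categories; see also \cite{CKM}.

\begin{proposition}\label{goursat}
Let $\C_1,\C_2$ be non-degenerate and completely anisotropic. Let $A\in\C_1\boxtimes\C_2$ be a simple commutative algebra and let $\cL=(\C_1\boxtimes\C_2)_A^{loc}$. There are tensor subcategories $\K_i\subset\C_i$ such that

(1) $\K_1\simeq\K_2^{rev}$ as braided categories;

(2) $\K_1'$ and $\K_2'$ embed in $\cL$ as braided tensor subcategories which centralize each other, and $\FP(\cL)\le2\,\FP(\K_1'\vee\K_2')$.
\end{proposition}

\begin{proof}
Let $F$ be the free module functor. By Lemma \ref{embed}, its restrictions $F_i$ to $\C_i$ are equivalences onto tensor subcategories of $(\C_1\boxtimes\C_2)_A$. Let $\K$ be the intersection of these subcategories and let $\K_i=F_i^{-1}(\K)$.

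The central structure of $F$ gives half-braidings $\sigma_{U,M}:F(U)\otimes M\to M\otimes F(U)$, which are natural in the module $M$. For $X\in\C_1$ and $Y\in\C_2$, the morphisms $\sigma_{X,F(Y)}$ and $\sigma_{Y,F(X)}$ are mutually inverse, since $X$ and $Y$ centralize each other. By naturality, the braidings on $\K$ transported from $\K_1$ and from $\K_2$ are reverse to each other. This proves (1).

A morphism $X\boxtimes Y\to A$ corresponds by adjunction to a morphism from $F_1(X)$ to a dual of $F_2(Y)$. The image of the latter lies in $\K$. So the former factors through $\bar X\boxtimes\bar Y$ for some quotients $\bar X\in\K_1$ of $X$ and $\bar Y\in\K_2$ of $Y$. Since $A$ is a quotient of a sum of objects $X\boxtimes Y$, we get $A\in\K_1\boxtimes\K_2$. Thus $A$ is also the algebra of the surjective central functor $\K_1\boxtimes\K_2\to\K$, and $\FP(A)=\FP(\K)$. It follows that
$$\FP(\cL)=\FP(\K_1')\,\FP(\K_2').$$
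The category $\K_1'\boxtimes\K_2'$ centralizes $A$, so $F$ restricts to a braided functor from it to $\cL$. Finally,
$$F_1(\K_1')\cap F_2(\K_2')\subset F_1(\K_1')\cap\K=F_1(\K_1'\cap\K_1)$$
has dimension at most $2$. Now (2) follows from \ref{known} (c).
\end{proof}

\subsection{Counting components}
Let $\mathsf G$ be the abelian group with a generator $\langle\B\rangle$ for each braided equivalence class of non-semisimple braided finite tensor categories, and with relations $\langle\B\rangle+\langle\B^{rev}\rangle=0$. It is a direct sum of copies of $\Z$ and $\Z/2$; the latter correspond to the categories with $\B\simeq\B^{rev}$. For a category $\K$ with finitely many components, let $\nu(\K)\in\mathsf G$ be the sum of $\langle\B\rangle$ over its components. For $x\in\W^{ns}$ put $\nu(x)=\nu(\C)$, where $\C$ is the completely anisotropic representative of $x$.

\begin{theorem}\label{nu}
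The map $\nu:\W^{ns}\to\mathsf G$ is a homomorphism with kernel $\W$.
\end{theorem}

\begin{proof}
Apply Proposition \ref{goursat} to a maximal algebra $A$. Then $\cL$ is the completely anisotropic representative of $[\C_1]+[\C_2]$. By Lemma \ref{index} and Proposition \ref{comp} (3), every component of $\cL$ lies in exactly one of $\K_1',\K_2'$. So $\nu(\cL)=\nu(\K_1')+\nu(\K_2')$. Proposition \ref{comp} (3) also gives $\nu(\C_i)=\nu(\K_i)+\nu(\K_i')$. Since $\K_1\simeq\K_2^{rev}$, we have $\nu(\K_1)+\nu(\K_2)=0$. Therefore $\nu(\cL)=\nu(\C_1)+\nu(\C_2)$.

By Proposition \ref{comp} (4), no cancellation occurs in the sum defining $\nu(\C)$ when $\C$ is non-degenerate and completely anisotropic. So $\nu(\C)=0$ if and only if $\C$ has no components, that is, $\C$ is semisimple.
\end{proof}

\subsection{Lifting elements of order two}
We need two results on semisimple categories.

(e) A braided fusion category $\cS$ with M\"uger center $\sVec$ embeds in a non-degenerate braided fusion category of dimension $2\,\FP(\cS)$, see \cite{JR}.

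(f) The class of a non-degenerate braided fusion category of dimension $4$ containing $\sVec$ lies in the cyclic group of order 16 generated by the Ising categories \cite[Section 5]{DNO}. This group is contained in $2\W$, because a generator has a square root in $\W$, see \cite[Section 6.4]{DMNO} or \cite{NRWZ}.

We also use the following construction. Let $\C_1,\C_2$ be non-degenerate categories containing $\K$ and $\K^{rev}$ respectively. Let $A$ be the algebra of the central functor $\K\boxtimes\K^{rev}\to\K$, and put $\C_1*_\K\C_2=(\C_1\boxtimes\C_2)_A^{loc}$. This category has Witt class $[\C_1]+[\C_2]$ and dimension $\FP(\C_1)\FP(\C_2)/\FP(\K)^2$. It receives a braided functor from the centralizer of $\K$ in $\C_1$. By Lemma \ref{embed}, this functor is an embedding if the centralizer is completely anisotropic.

\begin{proposition}\label{lift}
If $x\in\W^{ns}$ and $2x\in\W$, then $2x\in2\W$.
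\end{proposition}

\begin{proof}
Let $\C$ be the completely anisotropic representative of $x$, and let $\K\subset\C$ be generated by all the components. Apply Proposition \ref{goursat} to a maximal algebra in $\C\boxtimes\C$. The category $\cL$ is semisimple, and so are $\K_1'$ and $\K_2'$. By Proposition \ref{comp} (3), all the components of $\C$ lie in $\K_1$ and in $\K_2$. Hence the equivalence $\K_1\simeq\K_2^{rev}$ restricts to an equivalence $\K\simeq\K^{rev}$.

The category $\cS=\K'$ has no components, so it is semisimple. Both $\K$ and $\cS$ have M\"uger center $\E=\K\cap\cS$, which is $\Vect$ or $\sVec$. Put $d=\FP(\E)$. Choose a non-degenerate fusion category $\N\supset\cS$ of dimension $d\,\FP(\cS)$, using (e) if $d=2$.

The category $\D=\C*_\cS\N^{rev}$ has class $x-[\N]$ and dimension $d\,\FP(\K)$, and it contains $\cS'=\K$. By \ref{known} (c), the centralizer of $\K$ in $\D$ is $\E$. Since $\K\simeq\K^{rev}$, we can form $\D*_\K\D$. This category has class $2x-2[\N]$ and dimension $d^2$, and it contains $\E$. If $d=1$, it is $\Vect$. If $d=2$, it is semisimple by Lemma \ref{index}, and its class lies in $2\W$ by (f).
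\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{main basis}}
By Theorem \ref{main family} (3) and (4), we have $\nu([\C_q])=\langle\C_q\rangle$. By Proposition \ref{distinct}, the elements $\langle\C_q\rangle$ with $\mathrm{Im}\,q>0$ generate distinct summands $\Z$ of $\mathsf G$. Let $H$ be the sum of these summands and let $H'$ be the sum of the remaining ones. Then
$$\W^{ns}/\W\simeq\nu(\W^{ns})=H\oplus\bigl(H'\cap\nu(\W^{ns})\bigr).$$
The torsion subgroup of the last summand is killed by $2$. The quotient by this subgroup embeds in a free abelian group, so it is free. Thus $\W^{ns}/\W$ is a direct sum of copies of $\Z$ and $\Z/2$, with the classes of the $\C_q$ among the free generators.

Lift these generators to $[\C_q]$, and lift the other free generators arbitrarily. By Proposition \ref{lift}, the generators of order two lift to elements of order two. This splits the map $\W^{ns}\to\W^{ns}/\W$ and proves Theorems \ref{main} (1) and \ref{main basis}. Theorem \ref{main} (2) follows, since the torsion subgroup of $\W$ is killed by $32$, see \cite[Section 5]{DNO}. \qed

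\section{Questions}\label{questions}
Theorem \ref{main} determines $\W^{ns}/\W$ up to two cardinal numbers, and we have not been able to find either of them.

\begin{question}
Is the group $\W_2$ non-zero?
\end{question}

By Theorem \ref{nu}, this asks for a non-semisimple, non-degenerate, completely anisotropic category in which every component is equivalent to its own reverse. The analogous $2$-group for semisimple categories has infinite rank \cite{NRWZ}.

\begin{question}
Is the group $\W^{ns}$ countable?
\end{question}

For $\W$ this follows from Ocneanu rigidity, which is not available here.

Finally, our proof of complete anisotropy relies on \eqref{twist one}, which is special to the smallest prime $p$ allowed for $\mathfrak{so}_{2n}$. It is natural to ask about the other categories of \cite{CEO, OU}.

\begin{question}
Let $e\in\g$ be distinguished and not regular, and let $l$ be a large prime. Is the de-equivariantization of $\C(\g,e,l,q)$ by a maximal Tannakian subcategory of its M\"uger center completely anisotropic?
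\end{question}

\end{document}
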